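# Disconjugacy for Real Opers and Positivity of Hecke Operators

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In this paper we extend the disconjugacy theorem of real Schubert calculus from $SL_m$ to every complex simple group $G$. We work with rational Frenet curves in the flag variety of $G$, or equivalently with opers on $\mathbb P^1$ that have trivial monodromy. Suppose that all inflection points of such a curve are real. We show that on each real interval free of inflection points its flags are pairwise opposite and totally positive (Theorem 5.1). It follows that in the Gaudin model of any simple Lie algebra, with real marked points, the real Bethe roots lie between the marked points (Corollary 5.3).

For $SL_m$ a Frenet curve consists of the osculating flags of an $m$-dimensional space of polynomials, and its inflection points are the zeros of the Wronskian. If these zeros are real, so is the space [EG, MTV]. Eremenko [E] conjectured that no nonzero member of such a space has $m$ zeros on an interval where the Wronskian does not vanish. The case $m=2$ is in [EGSV]. Karp [K] restated the conjecture in terms of total positivity, and Karp and Purbhoo [KP] proved it using characters of symmetric groups. Types $B$, $C$ and $G_2$ reduce to their theorem through the standard representation. To our knowledge the analogous statement was open in types $D_n$ ($n\ge4$), $E_6$, $E_7$, $E_8$ and $F_4$. Our proof is uniform in the type and does not use [KP].

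The proof has two steps. In section 4 we show that the minors which measure the relative position of two flags on the curve are eigenvalues of explicit positive semidefinite operators, built from the Langlands dual Lie algebra. The idea of reading positivity from Gaudin eigenvalues is that of [KP], and the view of such operators as Hecke operators is that of [EFK]. Our operators are a form of the dynamical difference operators of [TV, EV], written with the extremal projectors of [AST]. In section 5 we pass from nonnegativity to positivity by creating two new inflection points. The main external input is the description of the Gaudin spectrum by opers [FFR, F, FFRy, R], stated as Theorem 3.1.

## 2. Frenet Curves

Let $G$ be a simply connected complex simple group of rank $r$, with opposite Borel subgroups $B=TU$ and $B^-=TU^-$. Write $\mathfrak g,\mathfrak b,\mathfrak h,\mathfrak u$ for the Lie algebras of $G,B,T,U$. Let $\alpha_i$, $\omega_i$, $f_i$ be the simple roots, the fundamental weights and the negative Chevalley generators. Fix an invariant form $(\ ,\ )$ which is positive on the real span of the coroots, and identify $\mathfrak h^*$ with $\mathfrak h$.

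Let $\rho$ be half the sum of the positive *coroots*, and let $\mathfrak g=\bigoplus\mathfrak g_j$ be the grading by $\operatorname{ad}\rho$. Put $f=\sum f_i$ and complete it to an $\mathfrak{sl}_2$-triple $(e,2\rho,f)$. Choose a basis $p_1,\dots,p_r$ of the centralizer of $e$ with $p_j\in\mathfrak g_{d_j}$. All $d_j$ are at least $1$.

A morphism $\varphi:\mathbb P^1\to G/B$ is a *Frenet curve* if its local lifts $g$ satisfy $g^{-1}g'\in\sum c_if_i+\mathfrak b$ with no $c_i$ identically zero. Its *type* at a point is the dominant coweight $\nu$ for which $\alpha_i(\nu)$ is the order of vanishing of $c_i$. A point of nonzero type is an *inflection point*.

We recall the Drinfeld–Sokolov normal form; see [F]. On $\mathbb C$, away from the inflection points, there is a local lift, unique up to the center, with
$$g^{-1}g'=f+A(z),\qquad A=\sum_j A_j\,p_j. \tag{2.1}$$
We always use this lift and call $A$ the *potential*. Both $A$ and $\operatorname{Ad}g$ are rational functions. At a point of type $\nu$ the function $A_j$ has a pole of order at most $d_j+1$. If $\bar A_j$ is its coefficient of that order, then $f-\rho+\sum\bar A_jp_j$ is conjugate to $-\nu-\rho$.

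Put $g(s,t)=g(s)^{-1}g(t)$, $\mathfrak b(z)=\operatorname{Ad}g(z)\,\mathfrak b$ and $\mathfrak u(z)=\operatorname{Ad}g(z)\,\mathfrak u$. In the rest of this section all points are finite and are not inflection points. We have
$$\varepsilon^{\rho}\,g(s,s+\varepsilon)\,\varepsilon^{-\rho}=\exp f+O(\varepsilon^2), \tag{2.2}$$
because the left side is $k(1)$, where $k(0)=1$ and $k^{-1}k'(x)=f+\sum\varepsilon^{d_j+1}A_j(s+\varepsilon x)p_j$.

For a dominant weight $\lambda$, let $\Delta_\lambda(g)$ be the coefficient of the lowest weight vector in $gv_\lambda$, where $v_\lambda$ is a highest weight vector. Normalize it by $\Delta_\lambda(\exp f)=1$. Then $\Delta_{\lambda+\lambda'}=\Delta_\lambda\Delta_{\lambda'}$, and $Bw_0B$ is the set where no $\Delta_{\omega_i}$ vanishes. Define
$$y_\lambda(s,t)=\Delta_\lambda(g(s,t)),\qquad Y_\lambda(s,t)=(t-s)^{-(\lambda,2\rho)}\,y_\lambda(s,t). \tag{2.3}$$
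The flags $\varphi(s)$ and $\varphi(t)$ are opposite exactly when no $y_{\omega_i}(s,t)$ vanishes. The function $Y_\lambda$ is the value of $\Delta_\lambda$ on the left side of (2.2). So it is holomorphic across the diagonal, equals $1$ there, and depends continuously on the potential.

Suppose that $\varphi(s)$ and $\varphi(t)$ are opposite. Choose a representative $\dot w_0$ with all $\Delta_\lambda(\dot w_0)=1$, and write $g(s,t)=\dot w_0\,u(t)\,h(t)\,u^+(t)$ with factors in $U^-$, $T$, $U$. Then $y_\lambda=\lambda(h)$. Comparing components of negative degree in (2.1) gives
$$\varphi(t)=g(s)\dot w_0\,u(t)B,\qquad u^{-1}u'=\sum_i c_if_i,\qquad c_i=\prod_j y_{\omega_j}(s,t)^{-\alpha_i(\check\alpha_j)}. \tag{2.4}$$
For $\lambda\in\mathfrak h$ let $\eta_\lambda(s,t)$ be the element of the Cartan subalgebra $\mathfrak b(s)\cap\mathfrak b(t)$ with image $\lambda$ in $\mathfrak b(t)/\mathfrak u(t)=\mathfrak h$. It equals $\operatorname{Ad}(g(t)u^+(t)^{-1})\lambda$. For a dominant weight $\lambda$ we therefore have
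$$\partial_t\log y_\lambda(s,t)=\big(\eta_\lambda(s,t),\operatorname{Ad}g(t)f\big). \tag{2.5}$$

**Lemma 2.6.** *a) If a Borel subalgebra $\mathfrak b'$ is not opposite to $\mathfrak b(t)$, then $\operatorname{Ad}g(t)f\notin\mathfrak b'+\mathfrak b(t)$. Thus $\varphi$ is not tangent at $t$ to any Schubert cell of positive codimension.*

*b) If $\dim\mathfrak u(s)\cap\mathfrak u(t)=1$, then some $y_{\omega_i}(s,\cdot)$ has a simple zero at $t$.*

*c) If $\xi\in\mathfrak g$ is orthogonal to $\mathfrak b(s)\cap\mathfrak b(t)$ for all $(s,t)$ in a nonempty open set, then $\xi=0$.*

For a), we use the fact that every $B$-conjugate of $f$ has a nonzero component along each $f_i$. If $w\ne w_0$, then some $f_i$ lies outside the $T$-stable subspace $\operatorname{Ad}(w^{-1})\mathfrak b+\mathfrak b$, and a) follows. In b) we have $g(s,t)\in Bw_0s_iB$ for some $i$, so $y_{\omega_i}(s,t)=0$. The derivative is nonzero by the same fact, because $w_0s_i$ carries $f_iv_{\omega_i}$ to a lowest weight vector.

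For c), shrink the open set so that the flags are opposite, and fix $s$. Write $\operatorname{Ad}(g(s)\dot w_0u(t))^{-1}\xi=\sum\xi_j(t)$ with $\xi_j\in\mathfrak g_j$. By (2.4), $\xi_j'=-[\sum c_if_i,\xi_{j+1}]$. By hypothesis $\xi_0=0$. Since $\operatorname{ad}\sum c_if_i$ is injective in positive degrees, $\xi_j=0$ for all $j\ge0$. Hence $\xi\in\mathfrak u(s)$. By symmetry $\xi\in\mathfrak u(t)$, so $\xi=0$. ∎

**Lemma 2.7.** *Let $\varphi,\varphi_1,\varphi_2,\dots$ be Frenet curves with no inflection points on $[a,a']\subset\mathbb R$, and let the potentials of the $\varphi_m$ converge uniformly there to that of $\varphi$. Suppose that for every $\varphi_m$ all the functions $y_{\omega_i}(a,\cdot)$ are positive on $(a,a']$. Then $\varphi(t)$ is opposite to $\varphi(a)$ for $a<t<a'$.*

Choose $a<t_1<t<t_2<a'$ with $\varphi(t_1)$ and $\varphi(t_2)$ opposite to $\varphi(a)$. Let $u_m$ and $c_{i,m}$ be as in (2.4) for $\varphi_m$ and $s=a$. The sequences $u_m(t_1)$ and $u_m(t_2)$ converge. Their images in $U^-/[U^-,U^-]$ differ by the integrals $\int_{t_1}^{t_2}c_{i,m}$, so these are bounded. Since $c_{i,m}>0$, Gronwall's inequality shows that $u_m(t)$ is bounded. Passing to a limit gives $g(a,t)\in\dot w_0U^-B$. ∎

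## 3. The Gaudin Algebra

Let $\check{\mathfrak g}$ be the Langlands dual Lie algebra. We identify its Cartan subalgebra with $\mathfrak h$ and extend $(\ ,\ )$ to an invariant form on it. Its roots form the set $\Phi$ of coroots of $G$, and its Weyl vector is $\rho$. Choose root vectors with $(e_\alpha,e_{-\alpha})=1$, so that $[e_\alpha,e_{-\alpha}]=\alpha$, and such that $e_\alpha^\dagger=e_{-\alpha}$ for a compact real form. Let $\Omega=\Omega_{\mathfrak h}+\sum_\alpha e_\alpha\otimes e_{-\alpha}$ be the Casimir tensor.

We write $V_\nu$ for the irreducible $\check{\mathfrak g}$-module of highest weight $\nu$, with its positive Hermitian form. A superscript $(k)$ denotes the action on the $k$-th factor of a tensor product.

**Theorem 3.1** ([FFR, F, FFRy, R]). *For each $n$ there are $S_1(z),\dots,S_r(z)$, where $S_j$ is a homogeneous polynomial of degree $d_j+1$ in $(z-z_1)^{-1},\dots,(z-z_n)^{-1}$ with coefficients in $(U(\check{\mathfrak g})^{\otimes n})^{\check{\mathfrak g}}$, with the following properties.*

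*a) For fixed $z_1,\dots,z_n$ all the $S_j(z)$ commute. Setting $z_{n-1}=z_n$ gives the coproduct of the elements for $n-1$ points. Applying the counit to one factor gives the elements for the remaining points.*

*b) $\sum_j(f,p_j)S_j(z)=\frac12\sum_{k,l}\Omega^{(kl)}/(z-z_k)(z-z_l)$.*

*c) Let the $z_k$ be distinct. As $\chi$ runs over the joint eigenvalues on the coinvariants $(V_{\nu_1}\otimes\dots\otimes V_{\nu_n})_{\check{\mathfrak g}}$, the function $\sum\chi(S_j(z))p_j$ runs over the potentials of all Frenet curves which have type $\nu_k$ at $z_k$ and no other inflection points on $\mathbb P^1$.*

*d) If moreover the $z_k$ are real, the action in c) is diagonalizable with simple joint spectrum.*

The construction is in [FFR], and the passage from eigenvalues to opers is in [F]. Completeness in c) and statement d) are in [R], which builds on [FFRy]. The residue of b) at $z_k$ is the Gaudin Hamiltonian $\Gamma_k=\sum_{l\ne k}\Omega^{(kl)}/(z_k-z_l)$.

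Call a Frenet curve *real-inflected* if all its inflection points lie in $\mathbb R$; in particular $\infty$ is not one of them. Fix such a curve $\varphi$, with potential $A$ and types $\nu_k$ at $z_1,\dots,z_n$. Put $V=\bigotimes V_{\nu_k}$. Let $V[0]$ be its zero weight space and $\Pi$ the orthogonal projection onto $V^{\check{\mathfrak g}}$. Let $\psi$ be the eigenfunctional on $V_{\check{\mathfrak g}}$ belonging to $\varphi$, viewed as a functional on $V[0]$.

We deform $\varphi$ by adding two marked points $s$ and $t$. For $\mu\in\mathfrak h$, place at $t$ the Verma module $M_\mu$ of highest weight $\mu$, and at $s$ the Verma module $M^-_{-\mu}$ of lowest weight $-\mu$. Their tensor product is induced from the trivial $\mathfrak h$-module. Hence $v\mapsto v_\mu\otimes v\otimes v_{-\mu}$ identifies $V[0]$ with $(M_\mu\otimes V\otimes M^-_{-\mu})_{\check{\mathfrak g}}$. The $S_j(z)$ for $n+2$ points thus act on $V[0]$, polynomially in $\mu$.

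Fix a real point $q$ different from the $z_k$. Call a function of $(\mu,s,t)$ *tame* if it is holomorphic near $\mathfrak h\times\{(q,q)\}$ and its Taylor coefficients in $s-q$, $t-q$ are polynomials in $\mu$. We use two facts about such functions.

* A holomorphic function of tame functions is tame, provided that the latter are constant on $\mathfrak h\times\{(q,q)\}$.
* *Density principle:* a tame function vanishes if, for each dominant coweight $\mu$, it vanishes for all real $s\ne t$ close enough to $q$. This holds because the dominant coweights are Zariski dense.

**Proposition 3.2.** *There is a tame joint eigenfunctional $\psi(\mu,s,t)$ on $V[0]$, with eigenvalues $A_j(z;\mu,s,t)$, such that:*

*a) $\psi(0,s,t)=\psi$, and $A(z;0,s,t)=A(z;\mu,q,q)=A(z)$;*

*b) for a dominant coweight $\mu$ and $s\neq t$ close enough to $q$, the function $A(z;\mu,s,t)$ is the potential of a Frenet curve which has type $\mu$ at $t$ and no inflection points outside $\{z_1,\dots,z_n,s,t\}$.*

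At $s=t=q$ the action on $V[0]$ is independent of $\mu$, by 3.1a. The coefficient of $(z-q)^{-2}$ in 3.1b then acts as half the Casimir operator of $V$, whose kernel is $V^{\check{\mathfrak g}}$. By 3.1a and 3.1d, the joint eigenvalue $A$ therefore has algebraic multiplicity one on $V[0]$. Choose a linear combination $S$ of finitely many values $S_j(z)$ for which it gives a simple eigenvalue.

Perturbing this eigenvalue gives a holomorphic eigenfunctional $\psi(\mu,s,t)$ of $S$, which we normalize on a fixed vector. By commutativity it is a joint eigenfunctional. The perturbation series shows that it is tame, and uniqueness gives a).

For b), consider the quotient $(V_\mu\otimes V\otimes V_\mu^*)_{\check{\mathfrak g}}$ of $V[0]$. At $s=t=q$ the eigenvalue $A$ occurs on it, since $V_\mu\otimes V_\mu^*$ contains the trivial module. Hence the perturbed eigenvalue occurs on it too, and 3.1c applies. ∎

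Over the common denominator $\big((z-s)(z-t)\prod(z-z_k)\big)^{d_j+1}$, the numerator of $A_j(z;\mu,s,t)$ has tame coefficients which are constant at $s=t=q$. Therefore the solution of (2.1) along any path avoiding $q$ and the $z_k$ is tame.

Now fix $\lambda\in\mathfrak h$, and let a dot denote the derivative at $\mu=0$ in the direction $\lambda$. Write $\gamma_k$ and $\gamma_t$ for the eigenvalues of the Gaudin Hamiltonians at $z_k$ and at $t$. Consider the form
$$\theta_\lambda=\operatorname{Ad}g(z)\,\dot A(z)\,dz.$$
If the solution of (2.1) is held fixed at the start of a path, then $\dot gg^{-1}$ at the end of the path is the integral of $\theta_\lambda$.

**Proposition 3.3.** *The form $\theta_\lambda$ is rational in $z,s,t$. For $s\ne t$ near $q$,*
$$\operatorname{Res}_{z=t}\theta_\lambda=-\eta_\lambda(s,t),\qquad \big(\eta_\lambda(s,t),\operatorname{Ad}g(t)f\big)=-\dot\gamma_t.$$

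The derivative $\dot\psi$ is the unique solution of a linear system with coefficients rational in $s,t$. This gives rationality. Put $\varepsilon=z-t$. By (2.2),
$$\operatorname{Ad}g(t)^{-1}\theta_\lambda=\sum_j\varepsilon^{d_j}\dot A_j\cdot\operatorname{Ad}(\varepsilon^{-\rho})\big(\operatorname{Ad}(\exp f)p_j+O(\varepsilon^2)\big)\,d\varepsilon,$$
and $\varepsilon^{d_j}\dot A_j$ has at most a simple pole. So the residue of this expression lies in $\mathfrak b$. Its pairing with $f$ is $\operatorname{Res}_{z=t}(f,\dot A)=\dot\gamma_t$. Its $\mathfrak h$-component is that of $\operatorname{Ad}(\exp f)\sum\dot{\bar A}_jp_j$.

By the density principle, $f-\rho+\sum\bar A_jp_j$ has the same invariants as $-\mu-\rho$ for all $\mu$. At $\mu=0$ conjugation by $\exp f$ carries it to the regular element $-\rho$. First order perturbation at this element shows that the $\mathfrak h$-component above is $-\lambda$.

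In the same way $\operatorname{Res}_{z=s}\theta_\lambda\in\mathfrak b(s)$. By the density principle the adjoint monodromy of (2.1) around each $z_k$ and around $\infty$ is trivial for all $\mu$, so $\theta_\lambda$ has no residue at these points. The residues at $s$ and $t$ thus sum to zero and lie in $\mathfrak b(s)\cap\mathfrak b(t)$. Both formulas follow. ∎

## 4. The Hecke Operators

Let $\lambda$ be a regular dominant weight of $G$. For $\tau\in[0,1]$ put
$$\Phi_\tau=\{\alpha\in\Phi:\tau(\alpha,\lambda)\in\mathbb Z\}.$$
Let $\check{\mathfrak g}_\tau\supset\mathfrak h$ be the reductive subalgebra with these roots. Let $\rho_\tau$ be its Weyl vector and $\Omega_\tau$ its Casimir tensor.

For $m\in\mathfrak h$ near $\rho$, let $M$ be the Verma module of $\check{\mathfrak g}_\tau$ with highest vector $v_{\rm top}$ of weight $m-\rho_\tau$. The subspace of $M\otimes V$ of weight $m-\rho_\tau$ is the direct sum of its singular vectors and the span of the images of the lowering operators. Let $\pi$ be the projection onto the singular vectors. For $v\in V[0]$ define $C_\tau(m)v\in V[0]$ to be the coefficient of $v_{\rm top}$ in $\pi(v_{\rm top}\otimes v)$.

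**Lemma 4.1.** *The operator $C_\tau(m)$ is well defined and holomorphic in $m$ near $\rho$. The operator $C_\tau(\rho)$ is Hermitian and positive semidefinite, and it is the identity on $V^{\check{\mathfrak g}}$. Moreover $C_0(\rho)=\Pi$.*

The proof is in the appendix.

Let $0=\tau_0<\dots<\tau_N=1$ consist of $\frac12$ and the values with $\Phi_\tau\ne\emptyset$. For $x\in\mathbb C^n$ put $D_j=\exp\big((\tau_j-\tau_{j-1})\sum_kx_k\lambda^{(k)}\big)$. For small $\kappa$ define
$$R(\kappa)=D_N\,C_{\tau_{N-1}}(\rho-\kappa\tau_{N-1}\lambda)\,D_{N-1}\cdots C_{\tau_1}(\rho-\kappa\tau_1\lambda)\,D_1\,\Pi=R_0+\kappa R_1+\cdots. \tag{4.2}$$
The *Hecke operator* is the endomorphism $Q_\lambda(x)=\Pi R_0$ of $V^{\check{\mathfrak g}}$.

Since $\Phi_\tau=\Phi_{1-\tau}$, the product $\Pi R_0$ is a palindrome. For real $x$ its factors are Hermitian, so it has the form $X^\dagger C_{1/2}(\rho)X$. Hence
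$$Q_\lambda(x)\ \text{ is positive semidefinite for } x\in\mathbb R^n. \tag{4.3}$$

**Theorem 4.4.** *Let $\varphi$ be real-inflected, and let $s,t$ lie in one component of $\mathbb R\smallsetminus\{z_1,\dots,z_n\}$. Put $x_k=\log\frac{z_k-s}{z_k-t}$. Then*
$$\psi\circ Q_\lambda(x)=Y_\lambda(s,t)\,\psi.$$

**Corollary 4.5.** *If $\varphi$ is real-inflected and $[s,t]\subset\mathbb R$ contains no inflection point, then $y_{\omega_i}(s,t)\ge0$ for all $i$.*

Indeed, (4.3) and the theorem give $Y_\lambda\ge0$ and $Y_\lambda Y_{\omega_i}=Y_{\lambda+\omega_i}\ge0$ for regular $\lambda$, and $Y_\lambda$ is nonzero on a dense set.

To prove the theorem we show that both sides satisfy the same differential equation in $t$. Let $a_\alpha^\pm(\tau)\in[0,1]$ be the limits, from the right and from the left at $\tau$, of the fractional part of $\tau(\alpha,\lambda)$. Define operators on $V[0]$ by
$$H^\pm_{k,\tau}(m)=\sum_{l\ne k}r^\pm_\tau(x_k-x_l)^{(kl)}-m^{(k)},$$
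where
$$r_\tau^\pm(x)=\tfrac12\coth\tfrac x2\;\Omega_{\mathfrak h}+\sum_{\alpha\in\Phi}\frac{e^{a^\pm_\alpha(\tau)x}}{e^x-1}\,e_\alpha\otimes e_{-\alpha}.$$

**Lemma 4.6.** $C_\tau(m)\,H^-_{k,\tau}(m)=H^+_{k,\tau}(m)\,C_\tau(m)$.

This is also proved in the appendix. Write $\partial_k=\partial/\partial x_k$. Conjugation by $D_j$ carries $\kappa\partial_k-H^+_{k,\tau_{j-1}}(m)$ to $\kappa\partial_k-H^-_{k,\tau_j}\big(m-\kappa(\tau_j-\tau_{j-1})\lambda\big)$. Also $H^-_{k,1}=H^-_{k,0}$. Put $H_k=H^-_{k,0}(\rho)$. Passing through all the factors of (4.2) gives $\kappa\partial_kR=[H_k,R]+\kappa\lambda^{(k)}R$. In orders $0$ and $1$ this reads
$$[H_k,R_0]=0,\qquad \partial_kR_0=[H_k,R_1]+\lambda^{(k)}R_0. \tag{4.7}$$

We next identify $H_k$ with a Gaudin Hamiltonian. By analytic continuation it suffices to prove the theorem for $s\ne t$ near a point $q$, so section 3 applies. On $V[0]=(M_\mu\otimes V\otimes M^-_{-\mu})_{\check{\mathfrak g}}$ we have
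$$\Omega^{(kt)}=\mu^{(k)}-\sum_{\alpha>0}e_{-\alpha}e_\alpha^{(k)},\qquad \Omega^{(ks)}=-\mu^{(k)}-\sum_{\alpha>0}e_\alpha e_{-\alpha}^{(k)},$$
where a root vector without a superscript acts diagonally on $V$. It follows that
$$H^-_{k,0}(\mu+\rho)=\sum_{l\ne k}\tfrac12\coth\tfrac{x_k-x_l}2\;\Omega^{(kl)}+\tfrac12\Omega^{(ks)}-\tfrac12\Omega^{(kt)}.$$

Put $x(z)=\log\frac{z-s}{z-t}$. The function $\frac12\coth\frac{x_k-x(z)}2$ differs by a constant from $1/\big(x'(z_k)(z_k-z)\big)$. It equals $\frac12$ at $s$ and $-\frac12$ at $t$. On coinvariants, the sum of the $\Omega^{(k\,\cdot)}$ over all the other $n+1$ points is minus the Casimir eigenvalue of $V_{\nu_k}$. Hence $H^-_{k,0}(\mu+\rho)$ equals $\Gamma_k/x'(z_k)$ plus a scalar independent of $\mu$. So $\psi(\mu,s,t)$ is an eigenfunctional of this operator, and its eigenvalue $E_k(\mu)$ satisfies
$$\dot E_k=\dot\gamma_k\,\frac{(z_k-s)(z_k-t)}{s-t},\qquad \dot\psi\circ(H_k-E_k(0))=\psi\circ(\lambda^{(k)}+\dot E_k). \tag{4.8}$$

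Let $v\in V^{\check{\mathfrak g}}$ be a joint eigenvector of the $n$-point Gaudin algebra. Such vectors span $V^{\check{\mathfrak g}}$, so it suffices to show that $F(s,t)=\psi(R_0v)$ equals $Y_\lambda(s,t)\psi(v)$. We have $\Pi H_kv=E_k'v$ for some scalars $E'_k$. Since $R_0=R_0\Pi$, (4.7) gives $H_kR_0v=E_k'R_0v$. If $E'_k\ne E_k(0)$ for some $k$, a condition independent of $s$ and $t$, then $F=0=\psi(v)$.

Otherwise $\psi([H_k,R_1]v)=0$, because $R_1=R_1\Pi$. Then (4.7) and (4.8) give $\psi(\partial_kR_0\,v)=-\dot E_kF$. Since $\partial x_k/\partial t=1/(z_k-t)$, we obtain
$$\partial_tF=\frac{\sum_k(z_k-s)\dot\gamma_k}{t-s}\,F.$$
The operator $\sum_k(z_k-s)\Gamma_k+(t-s)\Gamma_t$ is the sum of $\Omega$ over all pairs of points. On coinvariants it is $-\frac12$ times the sum of the $n+2$ Casimir eigenvalues, and those at $s$ and $t$ equal $(\mu,\mu+2\rho)$. Therefore
$$\sum_k(z_k-s)\dot\gamma_k+(t-s)\dot\gamma_t=-(\lambda,2\rho).$$
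Together with Proposition 3.3 and (2.5), this yields
$$\partial_tF=\Big(-\dot\gamma_t-\frac{(\lambda,2\rho)}{t-s}\Big)F=(\partial_t\log Y_\lambda)\,F.$$
At $t=s$ we have $Y_\lambda=1$ and $x=0$, so $F=\psi(v)$ by Lemma 4.1. This proves Theorem 4.4. ∎

*Remark 4.9.* As an example take $G=SL_3$, $V=\mathbb C^3\otimes(\mathbb C^3)^*$ and $\lambda=\omega_1+\omega_2$, and put $x=x_1-x_2$. The only interior factor is $C_{1/2}(\rho)$. It acts by $1$ and $\frac13$ on the parts of spin $0$ and $1$ for the highest root. This gives $Q_\lambda=(5+4\cosh x)/9$, which is the product of the two normalized minors $(e^{\pm2x/3}+2e^{\mp x/3})/3$.

## 5. The Disconjugacy Theorem

Let $U^-_{\ge0}$ be the semigroup generated by the elements $\exp(cf_i)$ with $c\ge0$. By [L] it is closed. Its totally positive part is $U^-_{>0}=U^-_{\ge0}\cap Bw_0B$, and this is a two-sided ideal in it.

**Theorem 5.1.** *Let $\varphi:\mathbb P^1\to G/B$ be a Frenet curve whose inflection points all lie on $\mathbb{RP}^1$, and let $I\subset\mathbb{RP}^1$ be an open interval containing none of them.*

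*a) If $t\in I$, $s\in\bar I$ and $s\ne t$, then $\varphi(s)$ and $\varphi(t)$ are opposite.*

*b) If $t_0<t_1<\dots<t_m$ lie in $I$, then $(\varphi(t_0),\dots,\varphi(t_m))$ is a $G$-translate of*
$$(w_0B,\ B,\ u_2B,\ u_2u_3B,\ \dots,\ u_2\cdots u_mB)$$
*with all $u_j\in U^-_{>0}$. That is, it is a positive configuration in the sense of [FG].*

We first prove a) for $s,t\in I$. Suppose that it fails. After a real Möbius transformation we obtain a real-inflected curve $\varphi$ and an interval $[a,b]\subset\mathbb R$ free of inflection points, such that $b$ is the first point to the right of $a$ at which $\varphi$ is not opposite to $\varphi(a)$. We call $b$ the *first conjugate point* of $a$.

Among all such triples $(\varphi,a,b)$, with any number and types of inflection points, choose one for which
$$\ell=\dim\mathfrak u(a)\cap\mathfrak u(b)$$
is least. This number is the codimension of the Bruhat cell $\mathcal C\subset G$ containing $g(a,b)$. By Corollary 4.5 the functions $y_{\omega_i}(a,\cdot)$ are nonnegative on both sides of $b$. Hence $\ell\ge2$, by Lemma 2.6b.

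Choose a real $q\notin[a,b]$ which is not an inflection point, and consider the family of Proposition 3.2. Fix a dominant coweight $\mu$, and let real $s\ne t$ tend to $q$. The corresponding curves $\tilde\varphi$ are real-inflected, and their potentials tend to $A$ uniformly near $[a,b]$.

We claim that $\tilde\varphi$ has a first conjugate point $\tilde b$, and that $\tilde b\to b$. Let $\delta>0$ be small. By continuity of the $Y_{\omega_i}$, eventually there is no conjugate point in $(a,b-\delta]$. Suppose that along some sequence there were none in $(a,b+\delta]$. By Corollary 4.5 the minors would be positive there, and Lemma 2.7 would make $\varphi(b)$ opposite to $\varphi(a)$. This proves the claim.

Thus $\tilde g(a,\tilde b)$ is close to $g(a,b)$. It lies either in $\mathcal C$ or in a cell of smaller codimension. By the choice of $\ell$ it lies in $\mathcal C$.

We now extend this conclusion to all $\mu$. By Lemma 2.6a we can choose local equations $F_1,\dots,F_\ell$ of $\mathcal C$ such that $F_1(g(a,z))$ has a simple zero at $z=b$. For the potential $A(z;\mu,s,t)$, the function $F_1(\tilde g(a,z))$ then has a unique zero $b^*(\mu,s,t)$ near $b$, and the functions $F_j(\tilde g(a,b^*))$ are tame. In the situation just considered $b^*=\tilde b$, and these functions vanish. By the density principle, $\tilde g(a,b^*)\in\mathcal C$ identically.

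Differentiate this at $\mu=0$ in any direction $\lambda\in\mathfrak h$. For all $s,t$ near $q$ we get
$$\int_a^b\theta_\lambda+\dot b^*\operatorname{Ad}g(b)f\ \in\ \mathfrak b(a)+\mathfrak b(b). \tag{5.2}$$
Since $\ell\ge2$, there is a nonzero $\xi\in\mathfrak u(a)\cap\mathfrak u(b)$ orthogonal to $\operatorname{Ad}g(b)f$. Pairing (5.2) with $\xi$ gives $\int_a^b(\xi,\theta_\lambda)=0$.

Fix a generic $s$ near $q$. The integrand is rational in $z$ and $t$, and its only pole in $z$ that moves with $t$ is $z=t$. So the integral is a meromorphic function of $t$ on $\mathbb C\smallsetminus[a,b]$, and it vanishes identically there. Its jump across $(a,b)$ is $\pm2\pi i\operatorname{Res}_{z=t}(\xi,\theta_\lambda)$. This rational function of $t$ is therefore zero.

By Proposition 3.3, $\xi$ is orthogonal to $\eta_\lambda(s,t)$ for all $\lambda\in\mathfrak h$ and all $s\neq t$ near $q$. Lemma 2.6c gives $\xi=0$, a contradiction. This proves a) for $s,t\in I$.

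For b), choose the coordinate so that $\infty$ is a point of $I$ preceding $t_0$. By what we have proved and Corollary 4.5, all $y_{\omega_i}(t_0,t)$ are positive for $t\in I$ to the right of $t_0$. So the $c_i$ in (2.4), with $s=t_0$, are positive. Therefore $u(t_{j-1})^{-1}u(t_j)$ lies in $U^-_{\ge0}$ for $j\ge2$. By a) it lies in $Bw_0B$, hence in $U^-_{>0}$.

It remains to treat an endpoint $s$ of $I$, which by symmetry we take to be the right one. By Lemma 2.6a we can choose $t_0<t$ in $I$ with $\varphi(t_0)$ opposite to $\varphi(s)$. Then the function $u$ just used extends continuously to $s$. By b), $u(t)^{-1}u(s)$ lies in $U^-_{>0}\,U^-_{\ge0}\subset Bw_0B$. This completes the proof. ∎

By Theorem 4.4, the operators $Q_\lambda(x)$ considered there are in fact positive definite. We also obtain the location of the real Bethe roots.

**Corollary 5.3.** *Let $z_1<\dots<z_n$ be real and let $\nu_1,\dots,\nu_n$ be dominant weights of $\check{\mathfrak g}$. Let $\zeta_1,\dots,\zeta_m$ be distinct complex numbers, different from the $z_k$, which solve the Bethe equations*
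$$\sum_k\frac{\alpha_{i_j}(\nu_k)}{\zeta_j-z_k}=\sum_{l\ne j}\frac{\alpha_{i_j}(\check\alpha_{i_l})}{\zeta_j-\zeta_l},\qquad j=1,\dots,m.$$
*If $\nu_\infty=\sum\nu_k-\sum\check\alpha_{i_j}$ is dominant, then every real $\zeta_j$ lies in $(z_1,z_n)$.*

Put $c_i=\prod_k(z-z_k)^{\alpha_i(\nu_k)}\prod_j(z-\zeta_j)^{-\alpha_i(\check\alpha_{i_j})}$. Solve $u^{-1}u'=\sum c_if_i$ with $u=1$ at some large real point. The Bethe equations say that $\varphi=uB$ is a Frenet curve with no inflection points other than the $z_k$ and $\infty$; see [F].

Let $\sigma=\nu_\infty+\rho$. As $t\to+\infty$, the element $t^\sigma u(t)t^{-\sigma}$ tends to $k(1)$, where $k(0)=1$ and $k^{-1}k'=\sum x^{\alpha_i(\nu_\infty)}f_i$. The increments of $k$ lie in $U^-_{\ge0}$, and by (2.2) a short increment inside $(0,1)$ lies in $U^-_{>0}$. So $k(1)\in Bw_0B$, and therefore $\varphi(\infty)=w_0B$.

By Theorem 5.1a, $\varphi(t)$ is opposite to $w_0B$ for every real $t\notin[z_1,z_n]$. Hence $u$ and the $c_i$ are regular at $t$. But $c_{i_j}$ has a double pole at $\zeta_j$. ∎

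## 6. Appendix

Here we prove Lemmas 4.1 and 4.6. Fix $\tau$. All sums over roots in this section run over $\Phi_\tau$.

Let $W$ be the subspace of $M\otimes V$ of weight $m-\rho_\tau$, and let $W'\subset W$ be the span of the images of the $e_{-\alpha}$, $\alpha>0$. Let $Z$ be the Casimir operator of $\check{\mathfrak g}_\tau$ minus the scalar $(m,m)-(\rho_\tau,\rho_\tau)$. On $W$ it equals $2\sum_{\alpha>0}e_{-\alpha}e_\alpha$, so $ZW\subset W'$.

On the higher weight spaces, and hence on $W'$, the eigenvalues of $Z$ have the form $2(m,\beta)+(\beta,\beta)$. Here $\beta$ runs over a finite set of nonzero sums of positive roots. These numbers are nonzero for $m$ near $\rho$. Thus $W=\ker Z\oplus W'$, and $\ker Z$ is the space of singular vectors in $W$. So $\pi$ is a spectral projection of $Z$. It is holomorphic in $m$ and commutes with all $\check{\mathfrak g}_\tau$-endomorphisms of $M\otimes V$.

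Take $m=\rho$. The weight $\rho-\rho_\tau$ is dominant and integral for $\check{\mathfrak g}_\tau$, so the contravariant Hermitian form on $M\otimes V$ is positive semidefinite. The projection $\pi$ is a real polynomial in $Z$, hence self-adjoint. Therefore
$$\langle C_\tau(\rho)v,v'\rangle=\langle\pi(v_{\rm top}\otimes v),\pi(v_{\rm top}\otimes v')\rangle,$$
and $C_\tau(\rho)$ is Hermitian and positive semidefinite. If $v$ is invariant, then $v_{\rm top}\otimes v$ is singular and $C_\tau(\rho)v=v$. For $\tau=0$ the module $M$ has highest weight zero, and taking the coefficient of $v_{\rm top}$ is a homomorphism $M\otimes V\to V$. So the image of $C_0(\rho)$ consists of singular vectors of weight zero, that is, of invariants. Hence $C_0(\rho)=\Pi$. This proves Lemma 4.1.

For Lemma 4.6, put
$$J_k=\sum_{l\ne k}\sum_{\alpha>0}\big(e_\alpha^{(k)}e_{-\alpha}^{(l)}-e_{-\alpha}^{(k)}e_\alpha^{(l)}\big),\qquad L_k=\tfrac12\sum_{l=1}^n\Omega_\tau^{(kl)}.$$
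For positive $\alpha\in\Phi_\tau$ we have $a^-_\alpha=a^+_{-\alpha}=1$ and $a^+_\alpha=a^-_{-\alpha}=0$. Thus
$$H^\pm_{k,\tau}(m)=H^0_k\mp\tfrac12J_k-m^{(k)}, \tag{6.1}$$
where $H_k^0=\sum_{l\ne k}r^0(x_k-x_l)^{(kl)}$ and $r^0=\frac12(r^+_\tau+r^-_\tau)$. Grade $\check{\mathfrak g}$ by the class of $\tau(\alpha,\lambda)$ in $\mathbb R/\mathbb Z$. Then $r^0(x)$ is a linear combination of the canonical tensors of pairs of opposite graded pieces. So $H^0_k$ commutes with $\check{\mathfrak g}_\tau$, and so does the operator
$$\tilde H_k=H_k^0-L_k-\Omega_\tau^{(kM)}$$
on $M\otimes V$.

On $V[0]$ we have
$$\sum_{\alpha>0}e_{-\alpha}e_\alpha^{(k)}=L_k+\tfrac12J_k-\rho_\tau^{(k)},\qquad \sum_{\alpha>0}e_{-\alpha}^{(k)}e_\alpha=L_k-\tfrac12J_k-\rho_\tau^{(k)}. \tag{6.2}$$
Modulo $W'$,
$$\Omega_\tau^{(kM)}(v_{\rm top}\otimes v)\equiv v_{\rm top}\otimes\Big((m-\rho_\tau)^{(k)}-\sum_{\alpha>0}e_{-\alpha}e^{(k)}_\alpha\Big)v.$$
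By (6.1) and (6.2), $\tilde H_k(v_{\rm top}\otimes v)\equiv v_{\rm top}\otimes H^-_{k,\tau}(m)v$.

Next let $w\in W$ be singular, with coefficient $v$ at $v_{\rm top}$. The coefficient of $v_{\rm top}$ in $\Omega_\tau^{(kM)}w$ is
$$\Big((m-\rho_\tau)^{(k)}-\sum_{\alpha>0}e^{(k)}_{-\alpha}e_\alpha\Big)v.$$
By (6.1) and (6.2), the coefficient of $v_{\rm top}$ in $\tilde H_kw$ is $H^+_{k,\tau}(m)v$. Since $\tilde H_k$ commutes with $\pi$, Lemma 4.6 follows. ∎
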